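# Self-similar Laplacians on all connected hyperbolic Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected Julia set of a hyperbolic rational map carries a strongly local resistance form that is self-similar under an iterate of the map and has sub-Gaussian heat kernel bounds. This includes all hyperbolic Sierpiński carpet Julia sets. For indecomposable maps with one attracting cycle, we prove existence and uniqueness of the conformally invariant Laplacian, the analogue of the one found by Rogers and Teplyaev on the basilica. The proofs use neither finite ramification nor symmetry.

## Introduction

Rogers and Teplyaev [RT] constructed a Dirichlet form on the Julia set of $z^2-1$ whose energy is multiplied locally by $\sqrt2$ under the dynamics. They proposed it as a model for general Julia sets.

Later work treated other quadratic polynomials [FS, ADS]. For rational maps, the strongest result I know is the existence and uniqueness theorem of Cao, Hassler, Qiu, Sandine and Strichartz [CHQSS] for the gasket-like Julia sets of certain maps $z^n+c/z^m$. All these sets are finitely ramified, so the problem is finite-dimensional. In that setting Sabot [S] gave general criteria. Peirone showed that self-similar energies can fail to exist [P2], but do exist after a suitable change of the defining maps [P1].

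On carpets the problem is infinite-dimensional. The known existence theorems [BB, KZ, CQ, K2] and uniqueness theorems [BBKT, CCQ] rely on Euclidean symmetries of the carpet. To my knowledge, no self-similar Laplacian of this kind was known on any carpet Julia set.

Let $f$ be a hyperbolic rational map with connected Julia set $J$. Put $f_*u(x)=\sum_{f(y)=x}u(y)$. For a measure $\nu$, define $f^*\nu$ by $f^*\nu(A)=\nu(fA)$ whenever $f$ is injective on $A$. A *weight* is a Lipschitz function $g:J\to(1,\infty)$.

**Definition.** A *$g$-self-similar form* for $f$ is a strongly local resistance form $(\mathcal E,\mathcal F)$ on $J$ whose resistance metric $R$ induces the usual topology, such that for all $u\in\mathcal F$,
$$u\circ f\in\mathcal F,\qquad f_*u\in\mathcal F,\qquad \Gamma(u\circ f)=g\cdot f^*\Gamma(u).$$
Here $\Gamma$ is the energy measure, given by $\int\psi\,d\Gamma(u)=\mathcal E(u,\psi u)-\frac12\mathcal E(u^2,\psi)$.

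Such a form is a regular Dirichlet form on $L^2(\mu)$ for every finite measure $\mu$ of full support [K1]. It therefore defines a Laplacian $\Delta$ and a diffusion.

**Theorem A.** *Let $f$ be any hyperbolic rational map with connected Julia set. Then some iterate $f^N$ has a $g$-self-similar form for some weight $g$.*

We prove a sharp abstract version, Theorem 4.1. It characterizes the expanding coverings of locally connected continua for which this conclusion holds.

Now let $f_0$ be postcritically finite, with postcritical set $P$ and $\#P\ge3$. A simple closed curve in $\hat{\mathbb C}\setminus P$ is *essential* if it has at least two points of $P$ on each side. A *multicurve* is a finite family of disjoint, pairwise non-isotopic essential curves. Call $f_0$ *indecomposable* if there is no nonempty multicurve $\mathcal C$ such that the essential components of $f_0^{-1}(\mathcal C)$ represent exactly the isotopy classes of $\mathcal C$. This is automatic when $\#P=3$.

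**Theorem B.** *Let $f_0$ be an indecomposable, postcritically finite, hyperbolic map with exactly one attracting cycle. Let $f$ be any map in its hyperbolic component, and let $g$ be any weight. There is exactly one $\theta>0$ for which $f$ has a $g^\theta$-self-similar form. This form is unique up to a scalar.*

Two choices of weight are canonical.

* **Constant weight.** There are a unique $\rho>1$ and, up to a scalar, a unique form with $\Gamma(u\circ f)=\rho f^*\Gamma(u)$. This is conformal invariance in the sense of [RT].
* **The weight $|f'|$**, measured in a conformal metric in which $f$ expands $J$. Then $R(x,y)\asymp|x-y|^\theta$, where $|x-y|$ is spherical distance.

Theorem B applies to the carpet Julia set of $z^2-1/(16z^2)$, and to open sets of carpet maps in infinitely many degrees (Section 6).

**Corollary C.** *For any $g$-self-similar form there are $\alpha>0$ and a probability measure $\mu$ with $f^*\mu=g^\alpha\mu$, for which the heat kernel satisfies*
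$$p_t(x,x)\asymp t^{-\frac{\alpha}{\alpha+1}},\qquad p_t(x,y)\le Ct^{-\frac\alpha{\alpha+1}}\exp\Big(-c\big(R(x,y)^{\alpha+1}/t\big)^{1/\alpha}\Big)\qquad(0<t\le1).$$
*If $g=\rho$ is constant, then $\mu$ is the measure of maximal entropy and*
$$\Delta(u\circ f)=\rho\deg f\cdot(\Delta u)\circ f.$$
*The spectral dimension is then $2\log\deg f/\log(\rho\deg f)$.*

The weight in Theorem A is not explicit, and no uniqueness is claimed there. Maps with critical points in $J$ are not treated.

**Method.** Following Grigor'yan and Yang [GY], we obtain local forms as $\Gamma$-limits of nonlocal ones. The difficulty is to bound the product of a resistance constant $a$ and a capacity constant $\kappa$. This is where earlier work on carpets uses symmetry.

For Theorem A we force the bound by choosing the weight with Brouwer's theorem. For Theorem B we show that failure of the bound produces an invariant partition of $J$ into continua, an analogue of Sabot's preserved relations [S], and we exclude this topologically. Uniqueness then follows by the subtraction argument of [BBKT].

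## 1. Expanding coverings

Let $(X,d)$ be a compact connected metric space, $f:X\to X$ a map, and $\Lambda>1$. Write $B_n(x,r)=B(x,r\Lambda^{-n})$. We assume:

* **(X1)** Open balls are path connected, and $\operatorname{diam}X>1000$.
* **(X2)** $f$ maps each $B_1(x,1000)$ bijectively onto $B(fx,1000)$, multiplying distances by $\Lambda$.

Then $f$ is a finite covering, and $f^N$ satisfies (X2) with $\Lambda^N$ in place of $\Lambda$. Weights and self-similar forms on $X$ are defined as above.

Lifting paths shows that the sets $f^{-n}(p)$ become dense as $n\to\infty$. Hence some inverse branch contracts a closed ball into itself, and $f$ has a periodic point. Taking preimages of its orbit, we fix a finite set $V_0$ with $f(V_0)\subset V_0$ that meets every ball of radius $1/10$. The sets $V_n=f^{-n}V_0$ increase, and $V_n$ meets every $B_n(x,1/10)$. We use two facts constantly.

* **(N1)** Each ball $B_n(x,1000)$ contains at most $\#V_j$ points of $V_{n+j}$.
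* **(N2)** Any two points of a path connected set $K$ are joined by a sequence with steps $<\Lambda^{-n}$, whose interior terms are distinct points of $V_n$ within $\Lambda^{-n}/10$ of $K$.

A function $\omega:V_n\to[0,\infty)$ is *$\delta$-admissible* if
$$\sum\{\omega(z):B_n(z,\tfrac12)\cap K\ne\emptyset\}\ge1$$
for every continuum $K$ of diameter at least $\delta$. Let $M_n(\delta)$ be the infimum of $\sum\omega^2$ over such $\omega$. Our basic condition is
$$\liminf_{n\to\infty}M_n(\delta)=0\quad\text{for every }\delta>0.\tag{M}$$
This is the combinatorial form of the condition that the Ahlfors regular conformal dimension be less than 2; see [BK, C]. We use only (M) itself.

An *$\varepsilon$-chain* is a finite sequence $\Pi$ with steps $<\varepsilon$. Put $\ell_\omega(\Pi)=\sum\{\omega(z):B_n(z,1)\cap\Pi\ne\emptyset\}$. Joining consecutive points by paths gives:

* **(N3)** If $\omega$ is $\delta$-admissible, then $\ell_\omega(\Pi)\ge1$ for every $\frac12\Lambda^{-n}$-chain $\Pi$ of diameter at least $\delta$.

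**Lemma 1.1.** *A connected hyperbolic Julia set satisfies (X1), (X2) and (M) for a metric $d$ that induces its topology and dominates the spherical metric.*

*Proof.* The set $J$ is locally connected. In a suitable conformal metric $\sigma$, the map $f$ expands small distances in $J$ by a factor at least $\Lambda>1$ [Mi, §19]. For a path $\gamma$ in $J$ put
$$L(\gamma)=\sup_{n\ge0}\Lambda^{-n}\operatorname{diam}_\sigma f^n(\gamma).$$
Let $d(x,y)$ be the infimum of $L$ over paths from $x$ to $y$. This is a metric with $d\ge\sigma$ and with path connected balls. It induces the topology of $J$, by local path connectedness.

For small paths $L(f\gamma)=\Lambda L(\gamma)$, and small paths lift to small paths. So $f$ maps small $d$-balls onto $d$-balls by similarities of ratio $\Lambda$. Multiplying $d$ by a large constant gives (X1) and (X2). It also makes balls of radius 1000 small compared with the distance from $J$ to the postcritical set.

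By Koebe's theorem, $\omega(z)=C_\delta|(f^n)'(z)|^{-1}$ is $\delta$-admissible for a suitable $C_\delta$. Pull back fixed small disjoint discs around the points of $V_0$ by $f^n$. The pullbacks are disjoint, have areas comparable to $\omega(z)^2$, and lie in shrinking neighbourhoods of $J$. Since $J$ has area zero, $\sum\omega^2\to0$. ∎

Call a continuous function *thin* if, for Lebesgue-almost every $\tau$, its level set at height $\tau$ contains no nondegenerate continuum.

**Lemma 1.2.** *Assume (M). Let $u$ be continuous on an open set $U$. Suppose that $\sum\operatorname{osc}(u;B_n(z,1))^2$, taken over $z\in V_n$ with $B_n(z,1)\subset U$, stays bounded as $n\to\infty$. Then $u$ is thin.*

*Proof.* Fix $\delta>0$. Along a subsequence of $n$, take $\delta$-admissible $\omega_n$ with $\sum\omega_n^2\to0$. Put $\phi_n=\sum_z\omega_n(z)1_{u(B_n(z,1))}$, summing over the same $z$. By Cauchy–Schwarz, $\int_{\mathbb R}\phi_n\to0$.

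If $\{u=\tau\}$ contains a continuum of diameter at least $\delta$, then $\phi_n(\tau)\ge1$ for large $n$. By Fatou's lemma these $\tau$ form a null set. ∎

## 2. Energy systems

A *class of weights* $\mathcal W$ is a set of the form $\{g:\lambda\le g\le\lambda',\ \operatorname{Lip}g\le\lambda'\}$ with $\lambda>1$. It is compact in $C(X)$. Unless stated otherwise, constants $C$ depend only on $(X,f,V_0,\mathcal W)$.

Put $g_n=\prod_{j<n}g\circ f^j$. By (X2), $g_n$ varies by at most a factor $C$ on each $B_n(x,1000)$. Define measures
$$D_n(u)=\sum_{x,y\in V_n,\ d(x,y)<\Lambda^{-n}}g_n(x)\,(u(x)-u(y))^2\,\delta_x .$$
We call these pairs $(x,y)$ the *edges of level $n$*, and write $D_n(u;A)$ for the mass of $A$.

If $d(x,y)<\Lambda^{-n}$, then
$$|u(x)-u(y)|^2\le C\lambda^{-n}\sum_{k\ge n}D_k(u;B_n(x,5)).\tag{2.1}$$
This holds for continuous $u$, and also for arbitrary functions on $V_*=\bigcup V_k$ when $x,y\in V_*$. To see it, let $x_k,y_k\in V_k$ be nearest to $x,y$. By (N1) and (N2), boundedly many edges of level $n$ join $x_n$ to $y_n$. Likewise, boundedly many edges of level $k+1$ join $x_k$ to $x_{k+1}$ and $y_k$ to $y_{k+1}$. Now use $g_k\ge\lambda^k$ and Cauchy–Schwarz.

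A *system* with weight $g$ consists of an algebra $\mathcal D\subset C(X)$, a number $s\ge0$, and measures $Q_n(u)$ for $u\in\mathcal D$ and $n\ge0$. There are three types.

* **Truncated at level $m$.** Here $Q_n=\sum_{n\le k\le m}D_k$, $\mathcal D=C(X)$ and $s=1$.
* **Discrete.** Here $Q_n=s\sum_{k\ge n}D_k$ with $s>0$, and $\mathcal D=\{u:Q_0(u;X)<\infty\}$. We require $\mathcal D$ to be dense in $C(X)$, and then call $g$ *subcritical*.
* **Local.** Here $Q_n=\Gamma$ is the energy measure of a $g$-self-similar form, $\mathcal D=\mathcal F$ and $s=0$.

They share the following properties.

**(S1)** Let $u\in C(X)$, let $h_1,\dots,h_k\in\mathcal D$, and let $U$ be open. Suppose that $|u(y)-u(z)|\le\sum_j|h_j(y)-h_j(z)|$ whenever $y\in U$ and $d(y,z)<\Lambda^{-n}$. If $U=X$, then $u\in\mathcal D$. If $u\in\mathcal D$, then
$$Q_n(u;A)^{1/2}\le\sum_jQ_n(h_j;A)^{1/2}\quad\text{for all Borel }A\subset U.$$

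**(S2)** $\mathcal D$ is preserved by $u\mapsto u\circ f$ and by $f_*$. For discrete and local systems,
$$Q_n(u\circ f^n)=g_n\cdot(f^n)^*Q_0(u),\qquad Q_0(f_*u;X)\le\deg f\cdot Q_0(u;X).$$
For truncated systems the first identity holds with $\le$.

**(S3)** $Q_{n+1}\le Q_n$, and
$$Q_0(u;X)\le Q_n(u;X)+s\sum_{k<n}D_k(u;X)\le Q_n(u;X)+C_ns\|u\|_\infty^2 .$$

For graph energies these follow from the definitions, since $f^n$ maps edges of level $n+k$ locally bijectively to edges of level $k$. For local systems, the hypothesis of (S1) makes $u$ locally a Lipschitz function of $(h_1,\dots,h_k)$, by McShane extension. So (S1) is the standard locality and contraction property of energy measures [FOT]. The bound for $f_*$ follows from Cauchy–Schwarz and $g\ge1$.

### The capacity constant

A *cutoff at $x$* is a function $\chi\in\mathcal D$ with $0\le\chi\le1$ that equals 1 on $B(x,1)$ and vanishes where $d(x,\cdot)>20$. Put
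$$\kappa=\sup_x\inf_\chi Q_0(\chi;X)\in(0,\infty).$$
It is finite because finitely many cutoffs serve all $x$.

Take a cutoff at $f^nx$ of energy at most $2\kappa$. Pull it back to $B_n(x,1000)$ and extend it by zero. The result $\chi_{x,n}\in\mathcal D$ equals 1 on $B_n(x,1)$ and vanishes off $B_n(x,21)$. The measure $Q_n(\chi_{x,n})$ is carried by $B_n(x,22)$, and
$$Q_n(\chi_{x,n};X)\le2\kappa\sup_{B_n(x,22)}g_n .\tag{2.2}$$
Let $K$ be a compact subset of an open set $U$. Taking the maximum of finitely many $\chi_{x,n}$ gives $\psi\in\mathcal D$, supported in $U$, with
$$1_K\le\psi\le1,\qquad Q_0(\psi;X)\le C_{K,U}(\kappa+s).\tag{2.3}$$
Hence every fixed finite open cover has a subordinate partition of unity with energies at most $C(\kappa+s)$.

**Lemma 2.1 (interpolation).** *For $u\in C(X)$ there is $I_nu\in\mathcal D$ that equals $u$ on $V_n$ and satisfies*
$$Q_n(I_nu;X)\le C(\kappa+s)D_n(u;X).$$
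*Each value $I_nu(x)$ is an average of values of $u$ in $B_n(x,1/4)$.*

*Proof.* Take a partition of unity subordinate to the sets $B(z,1/4)\setminus(V_0\setminus\{z\})$, $z\in V_0$. Pull it back by the branches of $f^{-n}$. This gives a partition of unity $(p_y)_{y\in V_n}$ with $Q_n(p_y;X)\le C(\kappa+s)g_n(y)$. Put $I_nu=\sum u(y)p_y$.

For $x\in V_n$, on $B_n(x,2)$ we have
$$I_nu-u(x)=\sum_{y\in V_n\cap B_n(x,3)}(u(y)-u(x))p_y.$$
By (S1), (N1) and (N2), $Q_n(I_nu;B_n(x,1))\le C(\kappa+s)D_n(u;B_n(x,4))$. Sum over $x\in V_n$. ∎

**Lemma 2.2 (cutting).** *Let $x\in X$, $\Lambda^{-n}\le1/100$, $0<\varepsilon<1$, $\omega:V_n\to[0,\infty)$ and $h_1,\dots,h_k\in\mathcal D$. Suppose that every $\varepsilon$-chain $\Pi\subset B(x,20)$ of diameter at least 10 satisfies*
$$\ell_\omega(\Pi)+\sum_j\operatorname{osc}(h_j;\Pi)\ge1 .$$
*Then there is a cutoff $w$ at $x$ with*
$$Q_0(w;X)\le C_0\kappa\sum_z\omega(z)^2\sup_{B_n(z,22)}g_n+2k\sum_jQ_0(h_j;B(x,21))+C_{n,\varepsilon}\,s,$$
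*where $C_0=4\,\#V_0$.*

*Proof.* Let $H$ range over the functions $h_j$ and $\omega(z)\chi_{z,n}$. Define
$$w(y)=\min\Big\{1,\ \inf_\Pi\sum_H\operatorname{osc}(H;\Pi)\Big\},$$
where $\Pi$ ranges over the $\varepsilon$-chains from $y$ to $X\setminus B(x,19)$. Then $w=0$ off $B(x,19)$.

A chain from $y\in B(x,1)$, stopped on leaving $B(x,19)$, lies in $B(x,20)$ and has diameter at least 10. If it meets $B_n(z,1)$, then $\chi_{z,n}$ has oscillation 1 on it. So $w=1$ on $B(x,1)$.

Adding one point to a chain shows that
$$|w(y)-w(y')|\le\sum_H|H(y)-H(y')|\quad\text{if }d(y,y')<\varepsilon.$$
Choose $m\ge n$ with $\Lambda^{-m}\le\varepsilon$. By (S1), $w\in\mathcal D$ and $Q_m(w)$ is carried by $B(x,21)$. No point lies in more than $\#V_0$ of the balls $B_n(z,22)$. So (S1) also gives the inequality of measures
$$Q_m(w)\le2\,\#V_0\sum_z\omega(z)^2Q_n(\chi_{z,n})+2k\sum_jQ_0(h_j).$$
Apply (2.2) and (S3). ∎

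**Lemma 2.3 (stability).** *Let $g^i\to g$ in $\mathcal W$, $m_i\to\infty$ and $K\ge1$. Suppose that the system with weight $g^i$ truncated at level $m_i$ has $\kappa\le K$. Then every $g'\in\mathcal W$ sufficiently close to $g$ is subcritical, and its discrete system with $s=1$ has $\kappa\le CK$.*

*Proof.* First consider $g$ itself. Fix $x$, and take cutoffs at $x$ with truncated energies at most $2K$. A subsequence converges pointwise on $V_*$. The limit $\chi$ satisfies $\sum_kD_k(\chi;X)\le2K$ for the weight $g$, and extends continuously to $X$ by (2.1). The pullbacks $\chi_{x,n}$ have finite energy and separate points. By Stone–Weierstrass, $g$ is subcritical, with $\kappa\le2K$.

For $z\in V_0$, (2.3) gives a function $\psi_z$ equal to 1 on $B(z,3)$ and supported in $B(z,10)$, with $\sum_kD_k(\psi_z;X)\le CK$. Consider any truncated system with weight $g'$, and mark its quantities by primes. Its interpolant $I_n\psi_z$ is a cutoff at every $x\in B(z,1/10)$. So Lemma 2.1 and (S3) give
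$$\kappa'\le\max_z\Big[\sum_{k<n}D'_k(\psi_z;X)+C(\kappa'+1)D'_n(\psi_z;X)\Big].$$
Fix $n$ with $CD_n(\psi_z;X)<1/4$ for all $z$. For $g'$ close to $g$ we obtain $\kappa'\le CK+\frac12(\kappa'+1)$, whatever the truncation level. Now apply the first paragraph to $g'$. ∎

### The resistance constant

For a discrete or local system, let $a$ be the least constant such that
$$|u(x)-u(y)|^2\le a\,Q_0(u;B(x,100))\quad\text{for all }u\in\mathcal D\text{ and }d(x,y)<1.$$
The product $a\kappa$ is unchanged when the system is multiplied by a scalar.

**Lemma 2.4.** *We have $a<\infty$ and $as\le C$. If $d(x,y)<\Lambda^{-n}$, then*
$$|u(x)-u(y)|^2\le a\,\Big(\inf_{B_n(x,100)}g_n\Big)^{-1}Q_0(u;B_n(x,100)).\tag{2.4}$$
*Consequently,*
$$D_n(u;X)\le Ca\,Q_0(u;X),\qquad\sum_{z\in V_n}\operatorname{osc}(u;B_n(z,1))^2\le Ca\lambda^{-n}Q_0(u;X).\tag{2.5}$$

*Proof.* For discrete systems, $as\le C$ by (2.1).

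For a local system, choose for each $x$ a function $0\le\psi\le1$ equal to 1 on $B(x,2)$ and supported in $B(x,100)$. We may assume $\mathcal E(\psi)\le K$ with $K$ independent of $x$. Choose $k$ so that $d<\Lambda^{-k}$ implies $R\le1/(4K)$.

Suppose that $d(x,y)<1$ and $|u(x)-u(y)|=1$. By (N2) there are $y',y''\in B(x,2)$ with $d(y',y'')<\Lambda^{-k}$ and $|u(y')-u(y'')|\ge1/l$, where $l=\#V_k+1$. Take an $l$-Lipschitz map $\Phi:\mathbb R\to[0,1]$ sending these two values to 0 and 1. Then
$$4K\le\mathcal E(\psi\,\Phi(u))\le2K+2l^2\,\Gamma(u;B(x,100)).$$
Hence $a<\infty$.

For (2.4), take $\psi\in\mathcal D$ equal to 1 on $B_n(x,200)$ and supported in $B_n(x,300)$. Then $v=f^n_*(\psi u)$ satisfies $v\circ f^n=u$ on $B_n(x,200)$. Apply the definition of $a$ to $v$, and use (S1) and (S2). Summing (2.4) and using (N1) gives (2.5). ∎

**Lemma 2.5.** *Assume (M). For every weight $g$, the weight $g^t$ is subcritical for small $t>0$. Every point of $X$ has arbitrarily small connected open neighbourhoods with totally disconnected boundary.*

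*Proof.* Choose a large $n$ and a 10-admissible $\omega$ with $C_0\sum\omega^2\le1/4$. Take $t$ with $(g_n)^t\le2$. By (N3) and Lemma 2.2, every truncated system with weight $g^t$ has $\kappa\le\kappa/2+C$. So Lemma 2.3 applies.

The functions $\psi$ of (2.3) for this subcritical weight are thin, by (2.5) and Lemma 1.2. For the second assertion, take a component of $\{\psi>\tau\}$ for a suitable $\tau\in(0,1)$. ∎

## 3. Passing to a local form

**Proposition 3.1.** *Let $Q^i$ be discrete systems with weights $g^i\to g$ in $\mathcal W$. Suppose that $a_i$ and $\kappa_i$ are bounded and that $s_i\to0$. Then there is a $g$-self-similar form.*

*Proof.* Write $Q^i$ for $Q^i_0$, and give infinite energy to functions outside its domain.

**The limit form.** Since $C(X)$ is separable, a subsequence of the total energies $\Gamma$-converges to a lower semicontinuous quadratic form $\mathcal E$ [DM, Theorems 8.5 and 11.10]. This means that $\mathcal E(u)\le\liminf Q^i(u_i;X)$ whenever $u_i\to u$ uniformly, and that for each $u$ some such sequence has $Q^i(u_i;X)\to\mathcal E(u)$.

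By (S1), $\mathcal F=\{\mathcal E<\infty\}$ is an algebra and $\mathcal E$ is Markovian. By (2.4), sequences of bounded energy are equicontinuous, and
$$|u(x)-u(y)|^2\le C\lambda^{-n}\mathcal E(u)\quad\text{if }d(x,y)<\Lambda^{-n}.$$
By (2.3) and Arzelà–Ascoli, $\mathcal F$ separates points, so it is dense in $C(X)$. The displayed bound and lower semicontinuity show that $\mathcal F$ modulo constants is a Hilbert space. Thus $\mathcal E$ is a resistance form. The identity $(X,d)\to(X,R)$ is continuous, hence a homeomorphism.

**Optimal sequences.** Call a sequence $u_i\to u\in\mathcal F$ *optimal* if $Q^i(u_i;X)\to\mathcal E(u)$. Call $(w_i)$ *null* if it has bounded energy and $w_i\to0$ uniformly. A convergent sequence $(u_i)$ of bounded energy is optimal if and only if
$$Q^i(u_i,w_i;X)\to0\quad\text{for every null }(w_i).\tag{3.1}$$
For necessity, expand $\liminf Q^i(u_i\pm\varepsilon w_i;X)\ge\mathcal E(u)$. For sufficiency, subtract an optimal sequence with the same limit; the difference then has energy tending to zero.

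So optimal sequences form a vector space. By polarization and (3.1), $Q^i(u_i,v_i;X)\to\mathcal E(u,v)$ whenever $(u_i)$ is optimal and $v_i\to v$ has bounded energy.

**Localization.** On an edge $(x,y)$, write $\nabla u=u(x)-u(y)$ and $\bar u=\frac12(u(x)+u(y))$. Then
$$\bar\psi\,\nabla u\nabla w=\nabla u\nabla(\psi w)-\bar w\,\nabla u\nabla\psi,\qquad\bar\psi\,(\nabla u)^2=\nabla u\nabla(\psi u)-\tfrac12\nabla(u^2)\nabla\psi .$$
Sum these identities over all weighted edges, with $u_i\to u$ and $\psi_i\to\psi$ optimal and $(w_i)$ null. Since $s_i\to0$, the edges of any fixed level contribute $o(1)$. We may therefore replace $\bar\psi_i$ by $\psi(x)$. As $\mathcal F$ is dense, we obtain the weak convergence of measures
$$Q^i(u_i,w_i)\to0,\qquad Q^i(u_i)\to\Gamma(u).\tag{3.2}$$

**Strong locality.** Suppose that $u=0$ on an open set $U$. For a compact $K\subset U$, take $\psi_i$ as in (2.3). Then $w_i=\psi_iu_i$ is null. On compact subsets of the interior of $K$, the two sequences of measures in (3.2) differ by $o(1)$. Hence $\Gamma(u;U)=0$.

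If $v$ is constant near the support of $u$, it follows that $\Gamma(u)$ and $\Gamma(v)$ are carried by disjoint sets. So $\mathcal E(u,v)=0$.

**Self-similarity.** Let $u_i\to u$ be optimal. By (S2) and (S3), $u_i\circ f$ and $f_*u_i$ have bounded energy, so $u\circ f$ and $f_*u$ lie in $\mathcal F$.

We check (3.1) for $u_i\circ f$. Using partitions of unity of bounded energy, we may assume that all $w_i$ are supported in one ball $B_1(x,1)$. Let $\phi$ be the inverse branch of $f$ with $\phi(fx)=x$. By (S2) and (3.2),
$$Q^i(u_i\circ f,w_i;X)=\int g^i\circ\phi\ dQ^i(u_i,f_*w_i)+o(1)\to0,$$
because $(f_*w_i)$ is null. So $u_i\circ f$ is optimal. Finally, $Q^i(u_i\circ f)=g^i\cdot f^*Q^i(u_i)+o(1)$, and (3.2) gives $\Gamma(u\circ f)=g\cdot f^*\Gamma(u)$. ∎

## 4. Existence for all maps

Theorem A follows from Lemma 1.1 and the next theorem.

**Theorem 4.1.** *Let $(X,f)$ satisfy (X1) and (X2). Some iterate of $f$ has a self-similar form for some weight if and only if (M) holds.*

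*Proof of necessity.* Suppose that $f^N$ has such a form. Given $\delta>0$, compactness gives $u_1,\dots,u_k\in\mathcal F$ with $\sum_j|u_j(x)-u_j(y)|\ge1$ whenever $d(x,y)\ge\delta$. Then $\omega(z)=\sum_j\operatorname{osc}(u_j;B_n(z,1))$ is $\delta$-admissible. By (2.5), $\sum\omega^2\to0$ as $n\to\infty$ along multiples of $N$.

*Proof of sufficiency.* We embed a finite graph in $X$. The weight will be very large near its vertices and adjustable near its edges.

**Step 1: the graph.** We construct a finite graph $Z\subset X$ with the following properties. Its vertices include $V_0$. Its edges are arcs of diameter at most 2 that meet only at endpoints. Any $x,y\in V_0$ with $d(x,y)<1$ are joined by edges lying in $B(x,3)$.

Start with the vertices $V_0$ and treat the pairs $x,y$ in turn. Take an arc $\gamma\subset B(x,1)$ from $x$ to $y$. Let $Z'\subset B(x,3)$ be the union of the current vertices and edges that meet $\gamma$. It has finitely many components. If there are at least two, some subarc of $\gamma$ joins two of them and has interior disjoint from $Z'$. Add this subarc as an edge, and repeat until $Z'$ is connected. Then subdivide edges at the new endpoints.

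Let $q$ be the number of edges of $Z$. Write $v_e,v'_e$ for the endpoints of an edge $e$. By Lemma 2.5, choose connected open neighbourhoods $O_v$ of the vertices, with diameter $<1/10$ and totally disconnected boundaries. Make their closures disjoint, and let $\overline{O_v}$ meet only edges ending at $v$. The compact sets $e^\circ=e\setminus\bigcup_vO_v$ are then pairwise disjoint. For a set $S$ of edges put
$$Y_S=\bigcup_v\overline{O_v}\ \cup\ \bigcup_{e\in S}e^\circ .$$

**Step 2: a dichotomy for chains.** *There is $0<\delta<1$ such that, for every $S$, every $\delta$-chain of diameter at least 10 either meets both $O_{v_e}$ and $O_{v'_e}$ for some $e\in S$, or contains a point at distance $>5\delta$ from $Y_S$.*

Suppose not. A Hausdorff limit of offending chains gives a set $S$ and a continuum $K\subset Y_S$ of diameter at least 10, such that no $e\in S$ has both endpoints in $V'=\{v:K\cap O_v\neq\emptyset\}$. Put
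$$Y'=\bigcup_{v\in V'}\overline{O_v}\ \cup\ \bigcup_{e\in S}e^\circ .$$
The set $K\setminus Y'$ is open in $K$ and lies in the totally disconnected set $\bigcup_v\partial O_v$. Every nonempty open subset of $K$ contains a nondegenerate continuum, so $K\subset Y'$.

But each component of $Y'$ lies in a single $e^\circ$, or in the union of one $\overline{O_v}$ with the edges at $v$. It therefore has diameter less than 5, a contradiction.

**Step 3: the weights.** By (M), choose $N$ with $\Lambda^{-N}<\delta/200$ and a $\delta$-admissible $\omega$ on $V_N$ with
$$16\,C_0\sum\omega^2\le\tfrac12 .$$
Put $l=\#V_N+1$ and $G=(8l^2q)^2$.

For a set $T$, let $\beta_T:X\to[0,1]$ be a Lipschitz function equal to 1 on the $\delta$-neighbourhood of $T$ and to 0 off its $2\delta$-neighbourhood. On a Julia set we may take $\beta_T$ smooth. For $A=(A_e)\in[0,G]^q$ put
$$g_A=16+G\,\beta_{\bigcup_vO_v}+\sum_eA_e\beta_e .$$
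From now on all systems are those of the map $f^N$, with the same set $V_0$ and the weights $g_A$. Thus $C_0$ is unchanged, and level 1 for $f^N$ uses $V_N$ and the balls $B_N$. The constants below do not depend on $A$, $t$ or $m$.

**Step 4: choosing $A$.** Fix $t\ge1$ and a truncation level $m$. For the truncated system with weight $g_A$, put
$$c_e(A)=\inf\{Q_0(h;B(v_e,50)):\ h=0\text{ on }O_{v_e},\ h=1\text{ on }O_{v'_e}\}.$$
This is continuous in $A$, because only finitely many conductances occur, and each is positive and continuous in $A$.

Apply Brouwer's theorem to the map $A\mapsto(A_e+t-c_e(A))_e$ followed by the nearest-point projection onto $[0,G]^q$. A fixed point $A=A(t,m)$ satisfies
$$A_e>0\ \Rightarrow\ c_e(A)\le t,\qquad\qquad A_e<G\ \Rightarrow\ c_e(A)\ge t.\tag{4.1}$$

**Step 5: $\kappa\le Ct$.** Let $S=\{e:A_e>0\}$. Then $g_A=16$ off the $2\delta$-neighbourhood of $Y_S$. For each $e\in S$, choose a competitor $h_e$ for $c_e(A)$ with energy at most $2t$. Put $\omega'(z)=\omega(z)$ if $g_A\equiv16$ on $B_N(z,22)$, and $\omega'(z)=0$ otherwise.

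Fix $x$. We apply Lemma 2.2 with $\omega'$, with $\varepsilon=\frac12\Lambda^{-N}$, and with those $h_e$ for which $O_{v_e}$ meets $B(x,20)$. For these edges, $B(x,21)\subset B(v_e,50)$.

To check the hypothesis, let $\Pi\subset B(x,20)$ be an $\varepsilon$-chain of diameter at least 10. In the first case of Step 2, one of our $h_e$ has oscillation at least 1 on $\Pi$. In the second case, $\Pi$ has a subchain $\Pi'$ of diameter at least $\delta$ at distance $>3\delta$ from $Y_S$. Then $\ell_{\omega'}(\Pi')=\ell_\omega(\Pi')\ge1$ by (N3).

Lemma 2.2 now gives $\kappa\le\frac12\kappa+Ct$ for the truncated system. So its capacity constant is at most $Ct$, uniformly in $m$.

Let $m\to\infty$ along a subsequence on which $A(t,m)$ converges. By Lemma 2.3 we can fix a large $m$ such that, for $A=A(t,m)$, the weight $g_A$ is subcritical and its discrete system $Q$ with $s=1$ has $\kappa\le Ct$.

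**Step 6: $a\le C/t$ for this system.** Let $b$ be the least constant such that
$$|u(x)-u(y)|\le b\,Q_0(u;B(x,100))^{1/2}\quad\text{for }x,y\in V_0,\ d(x,y)<1.$$
Pull this back as in the proof of (2.4). The same inequality then holds for $x,y\in V_N$ with $d(x,y)<\Lambda^{-N}$, with the ball $B_N(x,100)$.

Join any two points at distance $<1$ by a sequence as in (N2), using $V_N$. Estimate its first and last steps by (2.4) and $g_A\ge16$, and its other steps by $b$. This gives $\sqrt a\le\frac12\sqrt a+lb$. Since $a<\infty$,
$$\sqrt a\le2lb.\tag{4.2}$$

Suppose that $g_A\ge G$ on the $\delta$-neighbourhood $T^\delta$ of a path connected set $T$. Then (N2) and (2.4) give
$$\operatorname{osc}(u;T)\le l\sqrt{a/G}\ Q_0(u;T^\delta)^{1/2}.$$
This applies to every $O_v$, and to every edge with $A_e=G$.

If $A_e<G$, let $r$ be the distance between the intervals $u(O_{v_e})$ and $u(O_{v'_e})$. When $r>0$, some $(1/r)$-Lipschitz function of $u$ is a competitor for $c_e(A)$. Since $Q$ dominates its truncation, (4.1) gives $r^2\le t^{-1}Q_0(u;B(v_e,50))$.

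In both cases,
$$|u(v_e)-u(v'_e)|\le\big(t^{-1/2}+2l\sqrt{a/G}\big)\,Q_0(u;B(v_e,50))^{1/2}.$$
By Step 1, $b\le q\,(t^{-1/2}+2l\sqrt{a/G})$. Together with (4.2) and the choice of $G$, this gives
$$\sqrt a\le2lq\,t^{-1/2}+\tfrac12\sqrt a .$$
Hence $a\le C/t$.

**Step 7: the limit.** The system $t^{-1}Q$ has $a\le C$, $\kappa\le C$ and $s=1/t$. Let $t\to\infty$ along a sequence on which $A$ converges, and apply Proposition 3.1. ∎

## 5. Prescribed weights and uniqueness

An *invariant partition* is a partition of $X$ into continua, called *classes*, with two properties. Its equivalence relation is closed in $X\times X$, and each component of the preimage of a class is a class.

Call $(X,f)$ *prime* if, for every invariant partition with a nondegenerate class, every thin function on $X$ that is constant on classes is constant. This property is invariant under topological conjugacy.

**Proposition 5.1.** *Suppose that $(X,f)$ is prime and satisfies (M). Then $a\kappa\le C$ for all discrete and local systems with weight in a given class $\mathcal W$.*

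*Proof.* Otherwise there are systems $Q^i$ with $a_i=1$ and $\kappa_i\to\infty$. By Lemma 2.4, the numbers $s_i$ are bounded.

**A nonconstant limit of bounded energy.** By the definition of $a$ and truncation, there are points with $d(x_i,y_i)<1$ and functions $0\le u_i\le1$ such that
$$u_i(x_i)=0,\qquad u_i(y_i)=1,\qquad Q^i_0(u_i;B(x_i,100))\le2.$$
Pass to a subsequence with $x_i\to x$. By (2.4) we may also assume that $u_i\to u$ uniformly on $B(x,40)$. By (2.4), (N1) and Lemma 1.2, $u$ is thin. It takes every value in $[0,1]$ on $B(x,2)$.

Choose $p\in B(x,2)$ such that the level set of $\tau=u(p)$ contains no nondegenerate continuum. Its compact subsets are zero-dimensional. So there are an open set $U$ with $p\in U\subset B(x,3)$ and a number $\eta>0$ such that $|u-\tau|>2\eta$ on $\partial U$. Put
$$v_i=(\eta-|u_i-\tau|)_+\,1_U .$$
For large $i$, $v_i$ vanishes on a fixed neighbourhood of $\partial U$. Hence, for a fixed $n$, its increments at distances $<\Lambda^{-n}$ are dominated by those of $u_i$. By (S1) and (S3), the total energies $Q^i_0(v_i;X)$ are bounded. The uniform limit of $v_i$ is nonconstant.

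**The limit partition.** Let $\mathcal A$ be the set of all uniform limits of sequences $(v_i)$ with $\sup_iQ^i_0(v_i;X)<\infty$. It is an algebra, and it is preserved by $v\mapsto v\circ f$ and by $f_*$. Its elements are thin, by (2.5) and Lemma 1.2.

Call a continuum *flat* if every $v\in\mathcal A$ is constant on it. Hausdorff limits of flat continua are flat. So the maximal flat continua form a partition whose equivalence relation is closed.

If $K$ is flat, then so is $f(K)$, because $v\circ f\in\mathcal A$. Conversely, suppose that $K$ is a continuum and $f(K)$ is flat. For $v\in\mathcal A$, all the power sums $f_*(v^k)$ are constant on $f(K)$. So $v$ takes finitely many values on $K$, and is therefore constant on $K$.

It follows that the partition is invariant. Since $\mathcal A$ contains a nonconstant thin function and $(X,f)$ is prime, every flat continuum is a point.

**The contradiction.** Let $v^1,v^2,\dots$ be dense in $\mathcal A$. For some $k\ge2$, every $(1/k)$-chain $\Pi$ of diameter at least 10 satisfies
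$$k\sum_{j\le k}\operatorname{osc}(v^j;\Pi)\ge2.$$
Otherwise a Hausdorff limit of chains would be a nondegenerate flat continuum.

For large $i$, apply Lemma 2.2 with $\omega=0$, taking the $h_j$ to be approximations to $kv^j$ of bounded energy. This bounds $\kappa_i$, a contradiction. ∎

**Theorem 5.2.** *Suppose that $(X,f)$ is prime and satisfies (M), and let $g$ be a weight. There is exactly one $\theta>0$ for which a $g^\theta$-self-similar form exists. The form is unique up to a scalar.*

*Proof.* **Existence.** Let $\theta=\sup\{t:g^t\text{ is subcritical}\}$. By Lemma 2.5, $\theta>0$.

For nonconstant $u$ and the weight $g^t$, (N2) gives $D_n(u;X)\ge c(\min g)^{tn}/\#V_n$ for large $n$, with $c>0$. Since $\#V_n=\#V_0(\deg f)^n$, we get $\theta<\infty$.

For every $t<\theta$ the weight $g^t$ is subcritical. Its discrete system with $s=1$ has $\kappa_t\to\infty$ as $t\uparrow\theta$. Otherwise Lemma 2.3 would make $g^t$ subcritical for some $t>\theta$.

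Divide this system by $\kappa_t$. Then $\kappa=1$ and $s\to0$, and $a$ is bounded by Proposition 5.1. Proposition 3.1 gives a $g^\theta$-self-similar form.

**Comparison with graph energies.** Let $\mathcal E$ be any self-similar form, extended by $\infty$ to $C(X)$. It is lower semicontinuous, and $I_nu\to u$ uniformly. So Lemma 2.1 and (2.5) give, for all $u\in C(X)$,
$$(Ca)^{-1}\sup_nD_n(u;X)\le\mathcal E(u)\le C\kappa\liminf_nD_n(u;X).\tag{5.1}$$

Suppose there were forms for two exponents $t<t'$. A nonconstant function in the domain of the second would have $D_n(u;X)\to0$ for the weight $g^t$. It would then have zero energy for the first form, which is impossible.

**Uniqueness.** Let $\mathcal E_1,\mathcal E_2$ be $g^\theta$-self-similar. By (5.1) they have the same domain and are comparable. Put $c=\inf\mathcal E_2(u)/\mathcal E_1(u)$, taken over nonconstant $u$.

A strongly local form satisfies
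$$\mathcal E(\psi\cos ku)+\mathcal E(\psi\sin ku)=k^2\int\psi^2d\Gamma(u)+\mathcal E(\psi).$$
Letting $k\to\infty$ shows that $\Gamma_2\ge c\,\Gamma_1$.

For $\varepsilon>0$ put $\mathcal E^\varepsilon=\mathcal E_2-(c-\varepsilon)\mathcal E_1$. This form is comparable to $\mathcal E_1$ and strongly local. Its energy measures are positive and obey the chain rule, so it is Markovian. Hence it is a $g^\theta$-self-similar form. By Proposition 5.1, $a_\varepsilon\kappa_\varepsilon\le C$ uniformly in $\varepsilon$.

By (5.1), with $C'$ independent of $\varepsilon$,
$$\mathcal E_1\le C'a_\varepsilon\,\mathcal E^\varepsilon,\qquad\mathcal E^\varepsilon\le C'\kappa_\varepsilon\,\mathcal E_1 .$$
Since $\inf\mathcal E^\varepsilon/\mathcal E_1=\varepsilon$, the first inequality gives $1/a_\varepsilon\le C'\varepsilon$. Thus $\kappa_\varepsilon\le CC'\varepsilon$, and the second inequality gives $\mathcal E^\varepsilon\le CC'^2\varepsilon\,\mathcal E_1$. Letting $\varepsilon\to0$ yields $\mathcal E_2=c\,\mathcal E_1$. ∎

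## 6. Indecomposable maps are prime

Maps in one hyperbolic component are topologically conjugate on their Julia sets [MSS]. Postcritically finite maps have connected Julia sets. So Theorem B follows from Lemma 1.1, Theorem 5.2 and the next proposition.

**Proposition 6.1.** *An indecomposable, postcritically finite, hyperbolic map $f$ with exactly one attracting cycle is prime on its Julia set.*

*Proof.* We use the standard shrinking property, a consequence of the expansion of the hyperbolic metric of $\hat{\mathbb C}\setminus P$. It says that the lifts under $f^n$ of a fixed compact arc or closed disc in $\hat{\mathbb C}\setminus P$ have diameters tending uniformly to 0.

Fix an invariant partition of $J$ with a nondegenerate class.

**Step 1: boundary curves are inessential.** Let $K$ be a class and $U$ a component of $\hat{\mathbb C}\setminus K$. Then $U$ is simply connected. Choose a simple closed curve $\gamma_U\subset U\setminus P$ that bounds, together with $\partial U$, an annulus $A_U$ disjoint from $P$. Its isotopy class is well defined, and it can be taken arbitrarily close to $K$. So any two such curves can be made disjoint, and the essential ones define a multicurve $\mathcal C$.

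A component $A'$ of $f^{-1}(A_U)$ is an annulus disjoint from $P$. It is bounded by a component $\gamma'$ of $f^{-1}(\gamma_U)$ and by a continuum lying in a class $K'\subset f^{-1}(K)$. Since $K'$ is connected and misses $A'\cup\gamma'$, we have $\gamma'=\gamma_{U'}$ for a complementary component $U'$ of $K'$.

Conversely, every class $K'$ is a component of $f^{-1}(K)$ for some class $K$. Let $U'$ be a complementary component of $K'$. A narrow collar of $\partial U'$ in $U'$ misses $f^{-1}(K)$, and so maps into some $A_U$. Thus every $\gamma_{U'}$ arises as above, up to isotopy.

Inessential curves have only inessential preimages. Hence the essential components of $f^{-1}(\mathcal C)$ represent exactly the classes of $\mathcal C$, and indecomposability gives $\mathcal C=\emptyset$. So every $U$ contains at most one point of $P$, or at least $\#P-1$ points of $P$.

**Step 2: some $U$ has $U\cap P=\{p\}$ with $p$ periodic.** Suppose not. By Step 1, every class then has a complementary component containing all of $P$, except possibly one non-periodic point. So every class lies in an open Jordan disc $W$ whose boundary misses $P$ and which contains no point of $P$, except possibly one non-periodic point.

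The relation is closed, so the set of points whose class lies in a given $W$ is open. Hence finitely many discs $W$ suffice.

For large $j$, the set $f^j(P)$ consists of periodic points. The components of $f^{-j}(\overline W)$ are then closed discs disjoint from $P$. So the diameters of the components of $f^{-n}(W)$ tend to 0. For each $n$, every class lies in such a component. All classes are therefore points, a contradiction.

**Step 3: each Fatou boundary lies in a class.** Take $U$ and $p$ from Step 2. Let $k$ be the period of $p$, and let $\Omega\subset U$ be its Fatou component. Let $U_n\supset\Omega$ be the component of $f^{-kn}(U)$ containing $p$. It is simply connected, because $U$ contains only one critical value of $f^{kn}$. Thus $\partial U_n$ is a continuum in $f^{-kn}(K)$, and so lies in one class.

Fix an equipotential curve $\gamma$ around $p$ in $\Omega$, and an arc in $U\setminus P$ from $\gamma$ to $\partial U$. Lifting them shows that the curves $\gamma_n=f^{-kn}(\gamma)\cap\Omega$ lie within distance $o(1)$ of $\partial U_n$. Every point of $\partial\Omega$ is a limit of points $z_n\in\gamma_n$. Since the relation is closed, $\partial\Omega$ lies in one class.

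There is only one attracting cycle, so every Fatou component eventually maps onto $\Omega$. Its boundary is connected, and therefore also lies in one class.

**Step 4: conclusion.** Let $v\in C(J)$ be nonconstant and constant on classes. Extend it to $\hat{\mathbb C}$ by its boundary value on each Fatou component. The extension is continuous, because a segment from a Fatou point to a point of $J$ meets the boundary of that point's component.

For all but countably many $\tau\in(\min v,\max v)$, the compact set $\{v=\tau\}$ lies in $J$. It separates the sphere, so it contains a nondegenerate continuum. Thus $v$ is not thin. ∎

**Carpet examples.** Let $n\ge2$ be even, let $c^{\,n-1}=-4^{-n}$, and put $f_0(z)=z^n+c/z^n$. For $n=2$ this is $z^2-1/(16z^2)$.

The critical values are $\infty$ and $\pm v$, where $v=2\sqrt c$. Since $v^{2n}=-c$, we have $\pm v\mapsto0\mapsto\infty$. So $f_0$ is hyperbolic, $P=\{\pm v,0,\infty\}$, and $\infty$ is the only attracting cycle. The points $\pm v$ lie neither in the Fatou component of $\infty$ nor in that of $0$. By the escape trichotomy [DLU], the Julia set is therefore a Sierpiński carpet.

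Indecomposability follows from an argument of McMullen (see [BEKP]). Write $f_0(z)=h(z^n)$ with $h(w)=w+c/w$, and put $P'=\{0,\infty,v^n\}$. Then $h(P')\subset P$.

Let $\gamma$ be a simple closed curve in $\hat{\mathbb C}\setminus P$. Each component of $h^{-1}(\gamma)$ bounds a disc containing at most one point of $P'$. Each component of the preimage of that disc under $z^n$ is a disc containing at most one point of $P$. So no curve has an essential preimage, and Theorem B applies to the whole hyperbolic component of $f_0$.

## 7. Proof of Corollary C

Let $\mathcal E$ be $g$-self-similar. If $\Lambda^{-n-1}\le d(x,y)<\Lambda^{-n}$, then
$$R(x,y)\asymp g_n(x)^{-1}.$$
The upper bound is (2.4). For the lower bound, test with $\chi_{x,n+j}$, where $j$ is fixed with $21\Lambda^{-j}\le\Lambda^{-1}$, and use (2.2). For $g=|f'|^\theta$, Koebe's theorem turns this into $R(x,y)\asymp|x-y|^\theta$.

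By the thermodynamic formalism for expanding maps [PU], there is a unique $\alpha>0$ for which $-\alpha\log g$ has pressure zero. There is then a probability measure $\mu$ of full support with $f^*\mu=g^\alpha\mu$. It satisfies $\mu(B_n(x,1))\asymp g_n(x)^{-\alpha}$. Since $g$ is bounded and $\min g>1$, it follows that $R$-balls of radius $r\le1$ have measure comparable to $r^\alpha$.

For a local resistance form on a compact connected space, this volume growth implies the two heat kernel bounds in the statement [Ku; K1, Theorem 15.10].

Finally, let $g=\rho$ be constant. Then $\rho^\alpha=\deg f$, and $\mu$ is the measure of maximal entropy. Polarization and a partition of unity give $\mathcal E(u\circ f,w)=\rho\,\mathcal E(u,f_*w)$. So for $u$ in the domain of $\Delta$ and $w\in\mathcal F$,
$$\mathcal E(u\circ f,w)=-\rho\int\Delta u\cdot f_*w\,d\mu=-\rho\deg f\int(\Delta u)\circ f\cdot w\,d\mu .$$
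This is the stated identity for $\Delta(u\circ f)$. The spectral dimension is $2\alpha/(\alpha+1)=2\log\deg f/\log(\rho\deg f)$. ∎

With $\deg f=2$ and $\rho=\sqrt2$, this formula gives the value $4/3$ found in [RT].
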